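\documentclass[letterpaper]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GF}{\mathrm{GF}_{p,\beta}}
\newcommand{\TP}{\mathrm{TP}_2}
\newcommand{\meno}{\medskip \noindent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\begin{document}
\sloppy

\title[Stable structures via $p$-adic limits of subtori]{Stable structures via $p$-adic limits of subtori}
\author{Claude}
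\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct an $\omega$-stable algebraically closed field with a definable multiplicative subgroup that meets varieties as the kernel of a character of large order is expected to. These are Poizat's green fields, which had been constructed in characteristic $0$. The obstacle was that the finiteness theorem for atypical intersections with cosets of subtori is false in characteristic $p$. We prove a replacement for it by taking $p$-adic limits of subtori. The replacement also yields the openness theorem of Bombieri, Masser, and Zannier in characteristic $p$, and Masser's conjecture on unlikely intersections for curves.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We fix a prime $p$ and an algebraic closure $\ff$ of $\ff_p$. This paper is about the following problem:
\begin{center}
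{\it Can a multiplicative character of an algebraically closed field of characteristic $p$ interact richly with addition and still give a stable structure?}
\end{center}
Tran \cite{Tran} pulled back the circular order of the unit circle $\bbT$ along an injective character $\ff^\times\to\bbT$, and showed that the resulting expansion of $\ff$ is model complete. Character sums make addition random with respect to this order. The price is $\TP$, which places the structure outside the stable, simple, and NIP theories. No other order does better: Proposition~\ref{orders} shows that every linear order on a field containing $\ff$ gives $\TP$. One can keep the kernel of a character instead of an order, but a generic multiplicative subgroup again has $\TP$ \cite{dElbee}. We will see that stability is regained when the kernel is thin enough to miss the varieties that it ought to miss.

\meno Counting suggests what this should mean. Fix a rational number $\beta$ with $0<\beta<1$. If a character of $\ff_q^\times$ has order about $q^\beta$, one expects a variety $V$ in $n$-space to have about $q^{\dim V-\beta n}$ points with all coordinates in the kernel. Such points should exist when this exponent is nonnegative for $V$ and for all its monomial images. Accordingly, call an irreducible variety $V\subseteq (K^\times)^n$ {\bf rotund} if $\dim\varphi(V)\geq\beta e$ for every surjective homomorphism of algebraic groups $\varphi:(K^\times)^n\to(K^\times)^e$. Consider the pairs $(K,G)$ such that:
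\begin{enumerate}
\item[(G1)] $K$ is an algebraically closed field of characteristic $p$, and $G$ is a divisible torsion-free subgroup of $K^\times$;
\item[(G2)] any $n$ multiplicatively independent elements of $G$ have transcendence degree at least $\beta n$ over $\ff$;
\item[(G3)] every rotund $V\subseteq(K^\times)^n$ has a point in $G^n$.
\end{enumerate}
Our first main result, proved in Section~\ref{sec:green}, is:

\begin{thm}\label{green}
The pairs satisfying \textup{(G1)}--\textup{(G3)} are the models of a consistent first-order theory $\GF$. This theory is complete and $\omega$-stable.
\end{thm}

\noindent The group $G$ has infinite index, and it is far from small. For $\beta\leq 1/2$ the lines $x_1+x_2=c$ with $c\neq0$ are rotund, so every nonzero element of $K$ is a sum of two elements of $G$.

\meno In characteristic $0$ and for $\beta=1/2$, these are the green fields of Poizat \cite{Poizat}, built by Hrushovski's amalgamation method \cite{HrushovskiSM}. They were later collapsed to bad fields of finite Morley rank \cite{BHMW,CaycedoHils}. All constructions known to us need characteristic $0$, because they rest on the so-called weak CIT \cite{Poizat,Zilber,BMZ}, a consequence of Ax's theorem \cite{AxSchanuel}. It says that the atypically large components of the intersections of a variety with cosets of subtori lie in cosets of finitely many proper subtori. This fails in characteristic $p$. The surface $x_1+x_2=x_3+x_4=1$ meets each of the two-dimensional subtori
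$$H_q=\{x_3=x_1^q,\ x_4=x_2^q\},\qquad q=p,p^2,p^3,\ldots,$$
in a curve, and no coset of a proper subtorus contains two of these curves.

\meno As $q$ grows, the equations of $H_q$ converge $p$-adically to $x_3=x_4=1$. The cosets of this limit also meet the surface in curves. Our second main result, proved in Sections~\ref{sec:ax} and~\ref{sec:uniform}, says that a finite list of such substitutes always exists. We write $\dim_a$ for the largest dimension of an irreducible component through $a$.

\begin{thm}\label{uniform}
Let $k$ be an algebraically closed field of characteristic $p$, and let $X\subseteq(k^\times)^n\times k^l$ be a variety, with fibers $X_b\subseteq(k^\times)^n$. There is a finite set $\cH$ of subtori of $(k^\times)^n$ with the following property. For every $b\in k^l$, every $a\in X_b$, and every subtorus $H$, there is $H'\in\cH$ with
$$\dim H'=\dim H\qquad\text{and}\qquad \dim_a(X_b\cap aH')\geq\dim_a(X_b\cap aH).$$
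\end{thm}

\noindent The axiomatization in \cite{Tran} depends on the fact that being contained in a coset of a proper subtorus is definable in families. That is the case of Theorem~\ref{uniform} in which $H$ has codimension one and $X_b\subseteq aH$.

\meno We also get two results in Diophantine geometry. An irreducible subvariety $W$ of an irreducible $V\subseteq(k^\times)^n$ is {\bf anomalous} if it lies in a coset of a subtorus of some codimension $e$ with $\dim W>\max(0,\dim V-e)$.

\begin{thm}\label{diophantine}
Let $k$ be an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item[(i)] For every irreducible $V\subseteq(k^\times)^n$, the union of the anomalous subvarieties of $V$ is Zariski-closed in $V$.
\item[(ii)] Let $C\subseteq(k^\times)^n$ be an irreducible curve with $n\geq2$. Suppose that any two monomials with linearly independent exponents are algebraically independent over $\ff_p$ as functions on $C$. Then only finitely many points of $C$ lie in algebraic subgroups of codimension $2$.
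\end{enumerate}
\end{thm}

\noindent In characteristic $0$, part (i) is due to Bombieri, Masser, and Zannier \cite{BMZ}. Part (ii) was conjectured by Masser \cite{Masser}, who proved it for $n=3$ and for certain lines.

\meno The proof of Theorem~\ref{uniform} combines the compactness of $p$-adic Grassmannians with an inequality of Ax--Schanuel type for $p$-adic exponents, Proposition~\ref{ax}. P.~Kowalski \cite{Kowalski} proved a version of Ax's theorem for formal maps in characteristic $p$, with applications to $p$-adic powers, and our inequality should be viewed as a variant of his. We prove it directly because we need it in terms of degrees of field extensions, a form which spreads out to a Zariski-open set. The argument adapts the use of first integrals in \cite{AxSchanuel}. Descent through the fields $K^{p^s}$ by logarithmic derivatives is familiar from the work of Derksen and Masser \cite{DerksenMasser}, and towers like ours are studied in general by Grabowski \cite{Grabowski}. Section~\ref{sec:green} follows the general plan of \cite{Poizat}.

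\meno Two other tame settings for characters should be mentioned. Hakobyan and Tran \cite{HakobyanTran} obtained an $\omega$-stable theory from an injective character with values in a second field. Hrushovski \cite{HrushovskiAx} obtained a simple theory of additive characters in continuous logic. Unlike these, and unlike \cite{Tran}, our theory does not come with a standard model. Since $G$ is torsion-free, $\ff$ itself carries no model of $\GF$, and the counting heuristic above is only motivation. We also do not obtain a field of finite Morley rank. By Wagner's theorem \cite{Wagner}, a bad field of characteristic $p$ would force the number of primes of the form $(p^n-1)/(p-1)$ to be finite.

\subsection*{Notations and conventions}
We let $s$ range over $\nn=\{0,1,2,\ldots\}$. Varieties are locally closed and need not be irreducible. The {\bf locus} of a tuple over an algebraically closed field is the smallest closed variety over that field which contains it. We write $\td$ for transcendence degree and $\acl$ for field-theoretic algebraic closure. For a finitely generated abelian group $\Gamma$, put $\Gamma_p=\Gamma\otimes\zz_p$. A subgroup is {\bf saturated} if the quotient is torsion-free.

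\section{An inequality for $p$-adic exponents}\label{sec:ax}

\noindent A monomial with $p$-adic exponents is not a function on a variety, but it is well defined modulo $p^s$-th powers for each $s$. We exploit this in two steps:
\begin{enumerate}
\item we attach a tower of subfields to a module of such exponents, and read off from it a number that behaves like the dimension of a fiber;
\item we show that this number can be large only because of monomials with integer exponents.
\end{enumerate}

\meno In this section, $k$ is a perfect field of characteristic $p$, and $K$ is a finitely generated extension of $k$ of transcendence degree $d$. We fix a free abelian group $M$ of finite rank, a homomorphism $m\mapsto x^m$ from $M$ to $K^\times$, and a $\zz_p$-submodule $E$ of $M_p$. For a subgroup $\Gamma\subseteq M$, put
$$r(\Gamma)=\td\big(\{x^m: m\in\Gamma\}/k\big).$$

\subsection{The tower of subfields}
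For (i)--(iii) below, see \cite[\S26]{Matsumura}. Part (iv) holds because the group in question embeds in the divisor group of a normal projective model of $K$.

\begin{fact}\label{pbasis}
We have the following:
\begin{enumerate}
\item[(i)] $[K:K^{p^s}]=p^{sd}$.
\item[(ii)] Elements $y_1,\ldots,y_\rho$ of $K$ are $p$-independent if and only if their differentials are linearly independent over $K$. In that case the monomials $y^j$ with $0\leq j_i<p^s$ are linearly independent over $K^{p^s}$.
\item[(iii)] If $f\in K\setminus K^p$, then $K$ is separable over $k(f)$. So $K$ is linearly disjoint over $k(f)$ from the perfect closure of $k(f)$.
\item[(iv)] The quotient of $K^\times$ by the subgroup of elements algebraic over $k$ is free abelian.
\end{enumerate}
\end{fact}

\noindent Define
$$E(s)=M\cap(E+p^sM_p)\qquad\text{and}\qquad K_s=K^{p^s}\big(x^m: m\in E(s)\big).$$
We have $E(s)=E(s+1)+p^sM$ and $pE(s)\subseteq E(s+1)$. Hence
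$$K_0=K,\qquad K_s=K_{s+1}K^{p^s},\qquad K_s^p\subseteq K_{s+1}.$$

\begin{lem}\label{decreasing}
The degrees $[K_s:K_{s+1}]$ form a nonincreasing sequence of powers of $p$.
\end{lem}

\begin{proof}
The extension $K_s/K_{s+1}$ is purely inseparable of exponent at most one, and it is generated by $K^{p^s}$. So its degree is some $p^j$, and it is generated by elements $a_1,\ldots,a_j$ of $K^{p^s}$. Then
$$K^{p^{s+1}}\subseteq K_s^p=K_{s+1}^p(a_1^p,\ldots,a_j^p)\subseteq K_{s+2}(a_1^p,\ldots,a_j^p).$$
Thus the $j$ elements $a_i^p$ generate $K_{s+1}$ over $K_{s+2}$, and this extension has degree at most $p^j$.
\end{proof}

\noindent Let $w=w(E)$ be the integer with $[K_s:K_{s+1}]=p^w$ for all large $s$. Then $[K:K_s]=O(p^{sw})$. Call the tower {\bf regular} if $[K:K_s]=p^{sw}$ for all $s$.

\begin{lem}\label{regular}
Let $s_0\in\nn$, $K'=K_{s_0}$, and $M'=E(s_0)$. Then $E\subseteq M'_p$, and the tower attached to $K'$, $M'$, and $E$ is $(K_{s+s_0})_s$. In particular, it is regular when $s_0$ is large, and it has the same $w$.
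\end{lem}

\begin{proof}
We have $M'_p=E+p^{s_0}M_p$, so $M'\cap(E+p^sM'_p)=E(s+s_0)$. The field $(K')^{p^s}$ is generated over $K^{p^{s+s_0}}$ by the $x^m$ with $m\in p^sM'$, and $p^sM'\subseteq E(s+s_0)$. So the $s$-th field of the new tower is $K_{s+s_0}$.
\end{proof}

\subsection{The inequality}
Let $\widehat K=\varprojlim K^\times/(K^\times)^{p^s}$. This is a $\zz_p$-module, which we write multiplicatively, and $m\mapsto x^m$ extends to a map $M_p\to\widehat K$. For $z\in\widehat K$, let $z^{(s)}\in K^\times$ be any representative of the $s$-th component of $z$. Put
$$Z=\{z\in\widehat K: z^{(s)}\in K_s\text{ for all }s\}.$$
This is a submodule of $\widehat K$ which contains $x^m$ for all $m\in E$.

\begin{lem}\label{integrals}
Suppose the tower is regular, and put $\rho=d-w$.
\begin{enumerate}
\item[(i)] $K_{s+1}\cap K^p=K_s^p$ for all $s$.
\item[(ii)] If all elements of $\bigcap_sK_s$ are algebraic over $k$, then $Z$ is generated by $\rho$ elements.
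\end{enumerate}
\end{lem}

\begin{proof}
By regularity, $[K_s:K^{p^s}]=p^{s\rho}$. Choose $m_1,\ldots,m_\rho\in E$ such that, with $y_i=x^{m_i}\in Z$, the elements $y_i^{(1)}$ are $p$-independent and generate $K_1$ over $K^p$. For $s\geq1$ the $y_i^{(s)}$ differ from these by $p$-th powers, so they are also $p$-independent. Fact~\ref{pbasis}(ii) and a comparison of degrees give
$$K_s=K^{p^s}\big(y_1^{(s)},\ldots,y_\rho^{(s)}\big).$$
Hence $K_{s+1}$ is spanned over $K_s^p$ by the monomials in the $y_i^{(s+1)}$ with exponents less than $p$. These monomials are linearly independent over $K^p$, which proves (i).

For (ii), let $z\in Z$ and $s\geq1$. Write $z^{(s)}$ as a polynomial in the $y_i^{(s)}$ with coefficients in $K^{p^s}$, and differentiate. This gives
$$\frac{dz^{(s)}}{z^{(s)}}=\sum_{i=1}^\rho f_i\,\frac{dy_i^{(s)}}{y_i^{(s)}}\qquad\text{with } f_1,\ldots,f_\rho\in K_s.$$
None of these logarithmic differentials depends on $s$, and those on the right are linearly independent. So the $f_i$ do not depend on $s$, and they lie in $\bigcap_sK_s$. They are therefore algebraic over the perfect field $k$, and so they lie in $K^p$.

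Now write $z^{(1)}=\sum_jc_j(y^{(1)})^j$ with $c_j\in K^p$ and $j\in\{0,\ldots,p-1\}^\rho$. The last display says that $c_j(j_i-f_i)=0$ for all $i$ and $j$. Thus only one $c_j$ is nonzero. For this $j$, the element $u=zy^{-j}$ of $Z$ has $u^{(1)}\in K^p$. By (i), the $p$-th root of $u^{(s+1)}$ lies in $K_s$ for each $s$. These roots define an element $z'\in Z$ with $z=y^j(z')^p$. Repeating the argument with $z'$ and passing to the limit, we get $z=y^\lambda$ for some $\lambda\in\zz_p^\rho$.
\end{proof}

\begin{prop}\label{ax}
There is a subgroup $\Gamma\subseteq M$ such that
$$r(\Gamma)+\rk E-\rk(E\cap\Gamma_p)\leq d-w(E).$$
\end{prop}

\begin{proof}
We use induction on $d$, for all perfect fields $k$ at once. By Lemma~\ref{regular}, we may assume that the tower is regular.

Suppose first that all elements of $\bigcap_sK_s$ are algebraic over $k$. This includes the case $d=0$. Let $\Gamma$ consist of the $m\in M$ with $x^m$ algebraic over $k$, so $r(\Gamma)=0$. By Fact~\ref{pbasis}(iv), the kernel of $M_p\to\widehat K$ is contained in $\Gamma_p$. By Lemma~\ref{integrals}(ii), the image of $E$ has rank at most $d-w$. The inequality follows.

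Now suppose $f\in\bigcap_sK_s$ is transcendental over $k$. If $f\in K^p$, then its $p$-th root is again in $\bigcap_sK_s$ by Lemma~\ref{integrals}(i). By Fact~\ref{pbasis}(iv) we can extract only finitely many such roots, so we may assume $f\notin K^p$. Let $k'$ be the perfect closure of $k(f)$, and let $K'=Kk'$. Then $K'$ is finitely generated over $k'$, of transcendence degree $d-1$, and its tower is $(K_sk')_s$. Since $k(f)\subseteq K_s$, Fact~\ref{pbasis}(iii) gives $[K':K_sk']=[K:K_s]$. So $w$ is unchanged. Take $\Gamma$ as given by the induction hypothesis for $K'/k'$. When we return from $k'$ to $k$, the number $r(\Gamma)$ grows by at most one and the right side grows by exactly one.
\end{proof}

\section{Uniformity for cosets of subtori}\label{sec:uniform}

\noindent We prove Theorem~\ref{uniform} in two steps:
\begin{enumerate}
\item on an irreducible variety, we find one dense open set on which the fibers of all monomial maps are controlled;
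\item we apply this to the components of the closure of the set where some fiber is large.
\end{enumerate}

\subsection{One open set for all monomial maps}
In this subsection, $k$ is algebraically closed of characteristic $p$, $V$ is an irreducible variety over $k$, and $x:V\to(k^\times)^n$ is a morphism. We use the notation of Section~\ref{sec:ax} with $K=k(V)$ and $M=\zz^n$. For a subgroup $\Lambda\subseteq M$, let $x^\Lambda$ be the map on $V$ given by the monomials in a basis of $\Lambda$. Its image has dimension $r(\Lambda)$.

\begin{lem}\label{spread}
For each submodule $E\subseteq M_p$, there are $s$ and a dense open $V_E\subseteq V$ with the following property. If $\Lambda\subseteq M$ satisfies $\Lambda_p+p^sM_p=E+p^sM_p$, and $W\subseteq V_E$ is an irreducible subvariety on which $x^\Lambda$ is constant, then $\dim W\leq w(E)$.
\end{lem}

\begin{proof}
Choose $s$ so large that $N=[K:K_s]$ is less than $p^{s(w(E)+1)}$. Let $R$ be the coordinate ring of a dense affine open subset of $V$. Let $R_s$ be the subring generated by $R^{p^s}$ and the $x^m$ with $m\in E(s)$. Its fraction field is $K_s$, so $R$ is a finite $R_s$-module of generic rank $N$. After inverting a nonzero element of $R^{p^s}$, we may assume that $R$ is generated by $N$ elements over $R_s$. Let $V_E$ be the corresponding open set.

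Take $\Lambda$ and $W$ as in the statement, and let $L=k(W)$. Then $E(s)=\Lambda+p^sM$. The monomials from $\Lambda$ are constant on $W$, so the image of $R_s$ in $L$ lies in $L^{p^s}$. The image of $R$ spans $L$ over $L^{p^s}$. Hence $p^{s\dim W}=[L:L^{p^s}]\leq N$.
\end{proof}

\noindent Fix a subgroup $\Lambda_0\subseteq M$. It will be zero except in the proof of Theorem~\ref{uniform}, where it records the parameters. For $\rk\Lambda_0\leq e\leq n$, put
$$r_e=\min\{r(\Lambda):\Lambda_0\subseteq\Lambda\subseteq M,\ \rk\Lambda=e\}.$$

\begin{prop}\label{generic}
There is a dense open $V^\circ\subseteq V$ with the following property. If $\Lambda\supseteq\Lambda_0$ has rank $e$, and $W\subseteq V^\circ$ is an irreducible subvariety on which $x^\Lambda$ is constant, then $\dim W\leq\dim V-r_e$.
\end{prop}

\begin{proof}
It is enough to treat one $e$ at a time. Let $\cE$ be the set of direct summands of $M_p$ which have rank $e$ and contain $\Lambda_0$. We first show that
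\begin{equation}\label{wbound}
w(E)\leq\dim V-r_e\qquad\text{for all }E\in\cE.
\end{equation}
Take $\Gamma$ as in Proposition~\ref{ax}. Replacing $\Gamma$ by $\Gamma+\Lambda_0$ raises $\rk(E\cap\Gamma_p)$ by exactly $\rk\Lambda_0-\rk(\Lambda_0\cap\Gamma)$, and raises $r(\Gamma)$ by at most this amount. So we may assume $\Lambda_0\subseteq\Gamma$. If $\rk\Gamma\geq e$, then a group of rank $e$ between $\Lambda_0$ and $\Gamma$ shows that $r_e\leq r(\Gamma)$. If $\rk\Gamma<e$, then a group of rank $e$ containing $\Gamma$ shows that $r_e\leq r(\Gamma)+e-\rk\Gamma$. In both cases
$$r_e\leq r(\Gamma)+e-\rk(E\cap\Gamma_p)\leq\dim V-w(E).$$

The set $\cE$ is closed in a Grassmannian over $\zz_p$, so it is compact. For each $E\in\cE$, take $s$ and $V_E$ as in Lemma~\ref{spread}. The members of $\cE$ which agree with $E$ modulo $p^s$ form an open neighborhood of $E$. Finitely many of these neighborhoods cover $\cE$. Let $V^\circ$ be the intersection of the corresponding sets $V_E$.

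Now take $\Lambda$ and $W$ as in the statement. Since $W$ is irreducible, we may replace $\Lambda$ by its saturation. Then $\Lambda_p\in\cE$, and Lemma~\ref{spread} and \eqref{wbound} give the bound.
\end{proof}

\subsection{Families and unlikely intersections}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Splitting $k^l$ according to which coordinates vanish, we may assume $X\subseteq(k^\times)^{n+l}$. Put $\Lambda_0=\{0\}\times\zz^l$. The saturated subgroups $\Lambda\supseteq\Lambda_0$ of rank $e$ correspond to the subtori $H\subseteq(k^\times)^n$ of codimension $e-l$. The fiber of $x^\Lambda$ on $X$ through $(a,b)$ is $(X_b\cap aH)\times\{b\}$.

Fix $e$ and $j$. Let $S_{e,j}$ be the union of all irreducible subvarieties $W\subseteq X$ of dimension at least $j$ on which $x^\Lambda$ is constant for some such $\Lambda$ of rank $e$. Let $V$ be an irreducible component of the closure of $S_{e,j}$ in $X$. Take $V^\circ$ as in Proposition~\ref{generic}, and shrink it so that it misses the other components. One of the varieties $W$ meets $V^\circ$, and this $W$ is contained in $V$. Hence $j\leq\dim V-r_e$, with $r_e$ computed on $V$.

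Choose a saturated $\Lambda_V\supseteq\Lambda_0$ of rank $e$ which attains $r_e$. Every component of every fiber of $x^{\Lambda_V}$ on $V$ has dimension at least $\dim V-r_e\geq j$. So $S_{e,j}$ is closed, and each of its points lies on a subvariety of dimension at least $j$ in a fiber of one of the finitely many maps $x^{\Lambda_V}$. Let $\cH$ consist of the subtori corresponding to these groups, for $l\leq e\leq n+l$ and $0\leq j\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diophantine}]
For (i), take $X=V$ and $l=0$ above. The union of the anomalous subvarieties is the union of the closed sets $S_{e,j}$ with $j>\max(0,\dim V-e)$.

For (ii), choose a finite tuple $b$ such that $C$ is defined over $\ff(b)$, and let $c$ be a generic point of $C$ over $k$. Let $V$ be the locus of $(c,b)$ over $\ff$, with its projection to the torus. Then $\dim V=\td(b/\ff)+1$, and the hypothesis says that $r_2=2$. Apply Proposition~\ref{generic} over $\ff$. Since $(c,b)\in V^\circ$, we have $(a,b)\in V^\circ$ for all but finitely many $a\in C$. Suppose such an $a$ satisfies two independent multiplicative relations. Then the locus of $(a,b)$ over $\ff$ has dimension at most $\dim V-2$. This is less than $\td(b/\ff)$, which is impossible.
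\end{proof}

\noindent The next corollary will make (G3) first-order.

\begin{cor}\label{rotunddefinable}
Let $(X_b)$ be a family as in Theorem~\ref{uniform}, defined over $\ff_p$. There is a formula which holds of $b$, in any algebraically closed field of characteristic $p$, exactly when $X_b$ is irreducible and rotund.
\end{cor}

\begin{proof}
Irreducibility and dimension are definable in families. Take $\cH$ as in Theorem~\ref{uniform} for $k=\ff$. Suppose $X_b$ is irreducible and $H$ is a subtorus, and write $X_b/H$ for the image of $X_b$ in the quotient torus. Then $X_b$ is covered by the finitely many constructible sets
$$\{a\in X_b:\dim_a(X_b\cap aH')\geq\dim X_b-\dim(X_b/H)\},$$
where $H'\in\cH$ and $\dim H'=\dim H$. One of them is dense, and for that $H'$ we have $\dim(X_b/H')\leq\dim(X_b/H)$. For each $H$, the existence of such an $H'$ for all irreducible $X_b$ is a first-order statement. So it passes from $\ff$ to every algebraically closed field of characteristic $p$. Rotundity can therefore be tested on the members of $\cH$.
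\end{proof}

\section{Green fields in characteristic $p$}\label{sec:green}

\noindent It remains to prove Theorem~\ref{green}. There are three steps:
\begin{enumerate}
\item we use Proposition~\ref{generic} to show that (G2) and its relative form survive in ultraproducts;
\item we show that the axioms allow us to realize every permitted extension of a subfield;
\item we count types.
\end{enumerate}

\subsection{Axiomatization}
A {\bf green field} is a pair $(K,G)$ satisfying (G1). We denote it by $K$ and call the elements of $G$ {\bf green}. We view $G$ as a $\qq$-vector space, and $g^{1/N}$ always means the green root of $g$. A {\bf subfield} is an algebraically closed subfield $A$, equipped with $G(A)=G\cap A$. Embeddings preserve both the green elements and the other elements. The letter $S$ ranges over finite-dimensional subspaces of $G$. For a subfield $A$, put
$$\delta(S/A)=\td(S/A)-\beta\dim\big(S/(S\cap A)\big).$$
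We say that $A$ is {\bf strong} in $K$, and write $A\leq K$, if $\delta(S/A)\geq0$ for all $S$. Condition (G2) says that $\ff\leq K$. Let $\cC$ be the class of green fields which satisfy it.

\meno For subfields $A\subseteq B$, the additivity of transcendence degree gives
\begin{equation}\label{submodular}
\delta(S/A)\geq\delta\big((S\cap B)/A\big)+\delta(S/B).
\end{equation}
Hence $\leq$ is transitive. Clearly a directed union of strong subfields is strong. If $A\leq K$ and $B\supseteq A$ is a subfield of finite transcendence degree over $A$, then $G(B)/G(A)$ is finite-dimensional, and
$$\delta(B/A)=\td(B/A)-\beta\dim\big(G(B)/G(A)\big)$$
is nonnegative. This quantity is additive in towers. It is a multiple of $1/\nu$, where $\nu$ is the denominator of $\beta$.

\begin{rem}\label{closure}
Let $A\leq K$, and let $c$ be a finite tuple from $K$. Among the subfields of finite transcendence degree over $A$ which contain $A$ and $c$, choose $B$ with $\delta(B/A)$ least. Then $B\leq K$, because $\delta(S/B)\geq\delta(\acl(BS)/B)\geq0$ for all $S$. For the same reason, any $B$ with $\delta(B/A)=0$ is strong in $K$.
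\end{rem}

\noindent The following lemma takes the place of the weak CIT in Poizat's construction.

\begin{lem}\label{ultraproducts}
Let $K$ be an ultraproduct of members $K_i$ of $\cC$.
\begin{enumerate}
\item[(i)] $K\in\cC$.
\item[(ii)] Let $B\in\cC$ have finite transcendence degree, let $\iota_i:B\to K_i$ be embeddings, and let $\iota:B\to K$ be the induced embedding. Suppose that for each $N$, almost all $i$ satisfy $\delta(S/\iota_iB)\geq0$ for all $S\subseteq G(K_i)$ of dimension at most $N$. Then $\iota B\leq K$.
\end{enumerate}
\end{lem}

\begin{proof}
We identify $\ff$ with a subfield of each $K_i$. In (ii) we do so by means of $\iota_i$.

Suppose (i) fails. Take a multiplicatively independent green $n$-tuple $g$ in $K$ with $\td(g/\ff)<\beta n$ and with $n$ least, and represent it by green tuples $g_i$. Let $V$ be the locus of $g$ over $\ff$. By minimality, $r_e\geq\beta e$ for all $e<n$. For almost all $i$, the tuple $g_i$ lies in the set $V^\circ$ of Proposition~\ref{generic} and differs from $(1,\ldots,1)$. Fix such an $i$, and let $e$ be the rank of the group of multiplicative relations of $g_i$. Since $G(K_i)$ is torsion-free, $e<n$. Applying the proposition to the locus of $g_i$ over $\ff$, we get
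$$\td(g_i/\ff)\leq\dim V-\beta e<\beta(n-e).$$
But $g_i$ spans a space of dimension $n-e$, and this contradicts $K_i\in\cC$.

For (ii), let $g$ be a green $n$-tuple in $K$ which is linearly independent over $G(\iota B)$, and represent it by green tuples $g_i$. We need $\td(g/\iota B)\geq\beta n$. Let $h$ be a basis of $G(B)$, and let $b$ be a transcendence basis of $B$. Let $V$ be the locus of $(g,\iota h,\iota b)$ over $\ff$, with its projection to the torus containing $(g,\iota h)$. This last tuple is multiplicatively independent, so (i) gives $r_e\geq\beta e$ for all $e$.

Choose $i$ such that $(g_i,\iota_ih,\iota_ib)\in V^\circ$ and the hypothesis holds with $N=n$. Let $e$ be the rank of the group of multiplicative relations of $(g_i,\iota_ih)$. Then $g_i$ spans a space of dimension $n-e$ over $G(\iota_iB)$, so $\td(g_i/\iota_iB)\geq\beta(n-e)$. Proposition~\ref{generic} now gives
$$\td(g/\iota B)+\td(B/\ff)=\dim V\geq\td(g_i/\iota_iB)+\td(B/\ff)+\beta e,$$
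and therefore $\td(g/\iota B)\geq\beta n$.
\end{proof}

\begin{cor}\label{axioms}
Conditions \textup{(G1)}--\textup{(G3)} define a nonempty elementary class. If $K\in\cC$ and $A\leq K$, then $A$ is strong in every elementary extension of $K$.
\end{cor}

\begin{proof}
The class $\cC$ is closed under ultraproducts and elementary substructures, so it is elementary. Condition (G3) is a first-order scheme by Corollary~\ref{rotunddefinable}.

Let $K\in\cC$, let $V$ be rotund over $K$, and let $g$ be a generic point of $V$ over $K$. Rotundity makes $g$ multiplicatively independent modulo $K^\times$. Choose a compatible system of roots of $g$, and make $\acl(Kg)$ a green field by adjoining these roots to $G$. Rotundity says exactly that $K\leq\acl(Kg)$, so the extension is in $\cC$. Starting from $(\ff,\{1\})$ and iterating, we reach a green field satisfying (G2) and (G3).

Every elementary extension of $K$ embeds over $K$ in an ultrapower. So for $A$ of finite transcendence degree, the last statement follows from Lemma~\ref{ultraproducts}(ii). By Remark~\ref{closure} and transitivity, a general $A\leq K$ is a directed union of such strong subfields.
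\end{proof}

\noindent Let $\GF$ be the theory of this class. A nonempty open subset of a rotund variety is rotund, so in a model of $\GF$ the green points of a rotund variety are Zariski-dense.

\subsection{Realizing strong extensions}
Extensions with $\delta=0$ are provided directly by (G3). We will obtain the others as limits, by means of the next lemma.

\begin{lem}\label{drop}
Let $A\leq B$ be distinct members of $\cC$ of finite transcendence degree. Suppose $\delta(A'/A)>0$ for every subfield $A'$ with $A\subsetneq A'\subseteq B$. Then for arbitrarily large $n$ there is a green field $B'\supseteq B$ of finite transcendence degree such that:
\begin{enumerate}
\item[(i)] $A\leq B'$ and $\delta(B'/A)=\delta(B/A)-1/\nu$;
\item[(ii)] $\delta(S/B)\geq0$ for all $S\subseteq G(B')$ of dimension less than $n$.
\end{enumerate}
\end{lem}

\begin{proof}
There are arbitrarily large $n$ for which $d=\beta n-1/\nu$ is an integer with $1\leq d\leq n-2$. Choose distinct $c_1,\ldots,c_n\in B$ with $c_1=0$, $c_2=1$, and $c_3\notin A$. Let $P$ be a monic polynomial of degree $d$ whose other coefficients are algebraically independent over $B$. Put $g_i=P(c_i)$ and $g=(g_1,\ldots,g_n)$, so $\td(g/B)=d$.

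We claim that $e$ monomials in $g$ with linearly independent exponents have transcendence degree $\min(e,d)$ over $B$. We may assume $e\leq d$. Choose a set $I$ of $e$ indices on which the matrix of exponents has a nonzero minor. The $g_i$ with $i\in I$ are part of an affine coordinate system on the space of monic polynomials of degree $d$. No other $g_j$ vanishes identically on their common zero set. So there is a valuation $B(g)^\times\to\zz^e$, trivial on $B$, which sends the $g_i$ with $i\in I$ to a basis and the other $g_j$ to zero. Our monomials have linearly independent values, and so they are algebraically independent.

In particular, $g$ is multiplicatively independent modulo $B^\times$. Let $B'=\acl(Bg)$, and let $G(B')$ be generated by $G(B)$ and a compatible system of roots of $g$. Let $S\subseteq G(B')$ have dimension $e$ modulo $G(B)$. By the claim,
$$\delta(S/B)=\min(e,d)-\beta e.$$
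This is nonnegative for $e<n$, because $d-\beta(n-1)=\beta-1/\nu\geq0$. It equals $-1/\nu$ for $e=n$. We get (ii) and the formula in (i).

It remains to show that $\delta(S/A)\geq0$. By \eqref{submodular}, we may assume $e=n$. Put $S_0=S\cap B$ and $A'=\acl(AS_0)$. The space $S$ is spanned by $S_0$ and a tuple $y=(g_1h_1,\ldots,g_nh_n)$ with $h_i\in G(B)$. Hence
$$\delta(S/A)=\delta(S_0/A)+\td(y/A')-\beta n,\qquad \td(y/A')\geq d.$$
If $A'\neq A$, then $\delta(S_0/A)\geq\delta(A'/A)\geq1/\nu$, and we are done. If $A'=A$, it is enough to show that $\td(y/A)>d$.

Suppose not. Then the locus of $y$ over $B$ is defined over $A$. For any set $I$ of $d+1$ indices, Lagrange interpolation gives the relation
$$\sum_{i\in I}\gamma_{I,i}\,y_i=1,\qquad\text{where }\ \gamma_{I,i}^{-1}=h_i\prod_{j\in I\setminus\{i\}}(c_i-c_j).$$
It defines the Zariski closure of the projection of the locus to the coordinates in $I$, so its coefficients lie in $A$. Take $I$ containing $1$ and $2$ but not $3$, and obtain $I'$ from $I$ by replacing $2$ with $3$. Then $c_3=\gamma_{I,1}/\gamma_{I',1}\in A$, a contradiction.
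\end{proof}

\begin{prop}\label{embedding}
Let $K\models\GF$, let $A\leq K$, and let $B$ be a green field of finite transcendence degree with $A\leq B$. Then $B$ embeds over $A$ as a strong subfield of an elementary extension of $K$.
\end{prop}

\begin{proof}
We use induction on $\nu\delta(B/A)$. By Corollary~\ref{axioms}, $A$ stays strong when we pass to elementary extensions.

Suppose $\delta(B/A)=0$. Let $g=(g_1,\ldots,g_n)$ be a basis of $G(B)$ over $G(A)$. Then $\td(B/A)=\beta n\leq\td(g/A)$, so $B=\acl(Ag)$. For $N\geq1$, let $V_N$ be the locus of $g^{1/N}$ over $A$ in the torus. It is rotund because $A\leq B$, so its green points in $K$ are dense. When $N$ divides $N'$, raising to the power $N'/N$ maps $V_{N'}$ dominantly to $V_N$. By compactness, some elementary extension $K^*$ contains a green tuple $g'$ such that $(g')^{1/N}$ is generic in $V_N$ over $A$ for every $N$. We get a field embedding $\iota:B\to K^*$ over $A$ which sends $G(B)$ to green elements. Since
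$$0\leq\delta(\iota B/A)\leq\delta(B/A)=0,$$
there are no further green elements in $\iota B$. Moreover, $\iota B\leq K^*$ by Remark~\ref{closure}.

Now suppose $\delta(B/A)>0$. Let $A_0$ be maximal among the subfields between $A$ and $B$ with $\delta(A_0/A)=0$. Then $A\leq A_0\leq B$. By the previous case we may embed $A_0$ first and replace $A$ by $A_0$. Lemma~\ref{drop} now applies. For each $n$ that it provides, the induction hypothesis embeds $B'$ over $A$ as a strong subfield of an elementary extension $K_n$ of $K$. Let $\iota_n$ be the restriction of this embedding to $B$. By \eqref{submodular} and Lemma~\ref{drop}(ii), we have $\delta(S/\iota_nB)\geq0$ for all $S\subseteq G(K_n)$ of dimension less than $n$. A nonprincipal ultraproduct of the $K_n$ is an elementary extension of $K$. By Lemma~\ref{ultraproducts}(ii), the induced embedding of $B$ into it has strong image.
\end{proof}

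\begin{cor}\label{types}
Every isomorphism between strong subfields of models of $\GF$ is elementary. In particular, $\GF$ is complete.
\end{cor}

\begin{proof}
By taking directed unions, we may assume that the subfields have finite transcendence degree. Iterating Proposition~\ref{embedding} along an elementary chain, we can also assume that the two models satisfy its conclusion without further extension. By Remark~\ref{closure}, the isomorphisms between strong subfields of finite transcendence degree then form a back-and-forth system. For completeness, note that $\ff$ is strong in every model and has no green element other than $1$.
\end{proof}

\subsection{Counting types}
The last ingredient is the standard Kummer-theoretic bound on systems of roots.

\begin{lem}\label{kummer}
Let $A$ be an algebraically closed field of characteristic $p$, let $L$ be a finitely generated extension of $A$, and let $g\in(L^\times)^n$ be multiplicatively independent modulo $A^\times$. Up to conjugacy over $L$, the tuple $g$ has only finitely many compatible systems of roots.
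\end{lem}

\begin{proof}
Roots of $p$-power order are unique, so consider $N$ prime to $p$. By Fact~\ref{pbasis}(iv), the group generated by $g$ in $L^\times/A^\times$ has finite index $j$ in its saturation. So its image in $L^\times/(L^\times)^N$ has order at least $N^n/j$. By Kummer theory, the tuples of $N$-th roots of $g$ fall into at most $j$ conjugacy classes. The same bound holds in the inverse limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}]
In view of Corollaries~\ref{axioms} and~\ref{types}, only $\omega$-stability is left. Let $A$ be a countable model of $\GF$, and let $c$ be an element of an elementary extension $K$. Then $A\leq K$. By Remark~\ref{closure}, there is $B\leq K$ which contains $A$ and $c$ and has finite transcendence degree over $A$. By Corollary~\ref{types}, the type of $c$ over $A$ is determined by the isomorphism type of $(B,c)$ over $A$.

Let $g$ be a basis of $G(B)$ over $G(A)$, and let $b$ be a transcendence basis of $B$ over $A$. The isomorphism type of $(B,c)$ is determined by the field type of $(b,c,g)$ over $A$, together with the conjugacy class over $A(b,c,g)$ of the system of green roots of $g$. There are countably many possibilities for the first, and by Lemma~\ref{kummer} there are then finitely many for the second. So there are only countably many types over $A$.
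\end{proof}

\noindent Finally, we justify the claim in the introduction that orders cannot play the role that subgroups play here. Shelah and Simon \cite{ShelahSimon} showed that a linear order on an infinite vector space over $\ff_p$ always gives the independence property. Tran \cite{Tran} obtained $\TP$ for his orders from character sums. A circular order on $K^\times$ defines a linear order on $K$, so the next result includes that case.

\begin{prop}\label{orders}
Let $K$ be a field containing $\ff$, and let $<$ be any linear order on $K$. Then $(K,+,\times,<)$ has $\TP$.
\end{prop}

\begin{proof}
Fix $N\geq2$ and a large power $q$ of $p$. Split $\ff_q$ into $N$ consecutive intervals $J_1<\cdots<J_N$, each with at least $q/(2N)$ elements. Choose $a_1,b_1,\ldots,a_N,b_N\in\ff_q$ uniformly and independently.

Let $f$ be a map from $\{1,\ldots,N\}$ to itself. For $t\in\ff_q$, consider the event that $a_it+b_i\in J_{f(i)}$ for all $i$. These $q$ events are pairwise independent, and each has probability at least $(2N)^{-N}$. By Chebyshev's inequality, the probability that none occurs is at most $(2N)^N/q$. So for large $q$, one choice of the $a_i$ and $b_i$ admits a solution $t$ for every $f$.

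Now form the array whose entry $(i,j)$ is the formula $\min J_j\leq a_it+b_i\leq\max J_j$ in the variable $t$. The entries of each row are pairwise inconsistent, and every choice of one entry from each row is consistent. As $N$ was arbitrary, this gives $\TP$.
\end{proof}

\begin{rem}
Two questions remain open here. Does $\ff^\times$ itself have a subgroup $G$ of infinite index such that $(\ff,G)$ is stable and satisfies (G3)? Does a counterpart of $\GF$ arise as a limit of finite fields with characters of order about $q^\beta$? A positive answer to either would be an analogue of Ax's theorem \cite{Ax} in a range that the Weil bounds do not reach.
\end{rem}

\end{document}
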